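\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}
\newtheorem{maintheorem}{Theorem}
\newtheorem{maincorollary}[maintheorem]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\F}{\mathcal F}
\newcommand{\B}{\mathcal B}
\newcommand{\self}{\operatorname{sl}}
\newcommand{\lk}{\operatorname{lk}}
\newcommand{\Int}{\operatorname{int}}

\begin{document}
\title{Tight contact pairs and Reebless foliations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a closed oriented irreducible $3$-manifold carries a cooriented Reebless foliation if and only if it carries a positive and a negative tight contact structure with a common positively transverse vector field. The passage from contact structures to foliations was known under an extra hypothesis, either unique integrability (Colin--Firmo) or the existence of closed transversals through all points (Massoni). For rational homology spheres, irreducibility need not be assumed and follows from the theorem. As an application, a projectively Anosov flow supported by tight contact structures on a hyperbolic $3$-manifold forces a taut foliation, so no hyperbolic L-space carries such a flow.
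\end{abstract}

\maketitle

\section{Introduction}

Eliashberg and Thurston \cite{ET} showed that a taut foliation without spherical leaves is a limit of tight contact structures of both signs. For the weak foliations of an Anosov flow the two structures can be chosen to meet transversally along the flow \cite{Mit,ET}. A transverse pair of contact structures of opposite signs is a \emph{bi-contact structure}, and a flow directing its intersection is \emph{projectively Anosov} (pA). Such flows exist on every closed oriented $3$-manifold \cite{ADN}, and Salmoiraghi's extension of Goodman surgery \cite{Sal} produces explicit ones on hyperbolic manifolds. So they constrain the manifold only under a further assumption, and the natural one is tightness. This paper shows that tightness alone recovers a Reebless foliation.

Throughout, $M$ is a closed connected oriented $3$-manifold, and plane fields and foliations are cooriented. Following Colin and Firmo \cite{CF}, a \emph{positive pair} $(\xi_-,\xi_+)$ consists of a negative and a positive contact structure that are positively transverse to a common vector field. It is \emph{tight} if both structures are. Bi-contact structures and Eliashberg--Thurston approximations are positive pairs.

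Colin and Firmo attached to a positive pair a continuous plane field $\eta$. They proved that $M$ has a Reebless foliation if the pair is tight and $\eta$ is uniquely integrable; see also \cite{CH}. Unique integrability can fail, even for pA flows. Massoni \cite{Mas} proved that for a tight pair $\eta$ is nevertheless a limit of foliations. These are taut if every point lies on a loop positively transverse to both $\xi_\pm$. The case of tight pairs, and even of universally tight pairs, was left open there, and appears as a question in \cite{NY}.

\begin{maintheorem}\label{main}
Suppose that $M$ carries a tight positive pair, and that $M$ is irreducible or is a rational homology sphere. Then $M$ is irreducible and carries a Reebless foliation. If $M$ contains no incompressible torus, it carries a taut foliation.
\end{maintheorem}

Our foliations are topological. By \cite{Ca1} they can be isotoped to have smooth leaves and continuous tangent planes. We do not treat reducible manifolds with $b_1>0$.

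\subsubsection*{Applications to contact geometry}
Theorem \ref{main} gives a converse to the approximation theorem for Reebless foliations.

\begin{maincorollary}\label{iff}
For irreducible $M$ the following are equivalent.
\begin{enumerate}
\item $M$ carries a Reebless foliation.
\item $M$ carries a positive pair of universally tight contact structures.
\item $M$ carries a tight positive pair.
\end{enumerate}
If $M$ contains no incompressible torus, they are equivalent to the existence of a taut foliation.
\end{maincorollary}

Thus, for hyperbolic manifolds, the foliation side of the L-space conjecture is exactly a question about two tight contact structures with a common transverse vector field. Nothing is required of the dynamics of that vector field.

\subsubsection*{Applications to pA flows}
Nonino \cite{No} found an infinite family of hyperbolic manifolds with no tight bi-contact structure. We obtain a general obstruction.

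\begin{maincorollary}\label{pA}
A closed hyperbolic $3$-manifold with a tight bi-contact structure carries a taut foliation. In particular, every bi-contact structure on a hyperbolic L-space has an overtwisted member.
\end{maincorollary}

\subsubsection*{The unstable plane field}
A positive pair determines a flow tangent to $\xi_-\cap\xi_+$, with rest points where the two planes agree. Our main dynamical result says where $\eta$ cannot branch.

\begin{maintheorem}\label{wand}
Every positive pair can be deformed, by an arbitrarily $C^0$-small homotopy of positive pairs, so that $\eta$ is uniquely integrable near every wandering point of the flow.
\end{maintheorem}

For surface diffeomorphisms with a dominated splitting, results of this kind are due to Pujals and Sambarino \cite{PS}. We use the same idea of Denjoy type, but a volume estimate replaces the control of lengths, and this lets the argument pass through the rest points.

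The proof of Theorem \ref{main} runs as follows. The obstruction to tautness is the set of tori tangent to $\eta$. These may be compressible and may touch each other, and we do not try to exclude them. After a perturbation they branch only along finitely many attracting orbits, and they cut $M$ into circle bundles and tautly foliated pieces (Sections \ref{tori} and \ref{pieces}). If a boundary torus of a foliated piece bounds a solid torus on its other side, then unique integrability and the Bennequin inequality force a Reeb annulus on that torus. We then discard whatever the solid torus contained and refill it tautly (Section \ref{filling}).

\section{Positive pairs, pA flows and branching foliations}

\subsection{The flow of a pair}\label{flow}
We recall the construction of \cite{CF,Mas}, with the formulas we need. Write $\xi_\pm=\ker\alpha_\pm$ with $\alpha_\pm(Z)>0$ for a smooth vector field $Z$. Given a positive volume form $\Omega$, define $f_\pm$, $g_\pm$ and $X$ by
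\[
\alpha_\pm\wedge d\alpha_\pm=\pm f_\pm\Omega,\qquad
\alpha_\mp\wedge d\alpha_\pm=g_\pm\Omega,\qquad
\iota_X\Omega=\alpha_+\wedge\alpha_- .
\]
We scale $\Omega$ so that $f_\pm>1$. Let $\phi^t$ be the flow of $X$ and $\Delta$ its zero set. The pair is a bi-contact structure when $\Delta=\emptyset$. One computes $\operatorname{div}X=g_+-g_-$ and
\[
L_X\alpha_+=g_+\alpha_+-f_+\alpha_-,\qquad L_X\alpha_-=-f_-\alpha_+-g_-\alpha_- .
\]
Hence, away from $\Delta$, the plane field $\ker(\alpha_++e^\sigma\alpha_-)$ is invariant exactly when
\begin{equation}\label{ric}
X\sigma=G(x,\sigma),\qquad G(x,y)=g_++g_-+f_+e^{-y}-f_-e^{y}.
\end{equation}
Since $\partial_yG<-2$, this equation has exactly one bounded solution along each orbit. Call it $\sigma$. Let $\sigma_t(x)$ be the value at time $0$ of the solution along the orbit of $x$ that vanishes at time $-t$. The functions $\sigma_t$ are smooth, $|\sigma_t-\sigma|\le Ce^{-2t}$, and $X\sigma_t\to X\sigma$ uniformly. As $|D\sigma_t|\le Ce^{Ct}$, the function $\sigma$ is H\"older continuous. The \emph{unstable plane field} is
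\[
\eta=\ker\alpha,\qquad \alpha=e^{-\sigma/2}\alpha_++e^{\sigma/2}\alpha_- .
\]
It contains $X$, is transverse to $Z$, and is preserved by the flow of $\chi X$ for every smooth function $\chi$. The contact structures $\xi_\pm^t=\phi^t_*\xi_\pm$ converge uniformly to $\eta$ as $t\to+\infty$. For $t\ge0$, the plane $\xi_+^t(x)$ is the kernel of a convex combination of $\alpha_+$ and $\alpha$.

Put $\kappa=f_+e^{-\sigma}+f_-e^\sigma>2$ and
\[
r_u=\tfrac12(\operatorname{div}X+\kappa),\qquad r_s=\tfrac12(\operatorname{div}X-\kappa),
\]
\[
U_t(x)=\exp\Big(-\int_0^t r_u(\phi^{-\tau}x)\,d\tau\Big),\qquad
S_t(x)=\exp\Big(-\int_0^t r_s(\phi^{-\tau}x)\,d\tau\Big).
\]
Then $L_X\alpha=r_s\alpha$. So $S_t$ is the derivative of $\phi^{-t}$ on $TM/\eta$, the Jacobian of $\phi^{-t}$ on $\eta$ is $U_t$, and its full Jacobian is $U_tS_t$. Moreover
\begin{equation}\label{dom}
U_n/S_n\le e^{-2(n-k)}\,U_k/S_k\qquad(k\le n).
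\end{equation}
At a zero of $X$, differentiating $\alpha_+(X)=0$ shows that $DX$ takes values in $\eta$. So there $r_s=0$ and $\operatorname{tr}DX|_\eta=r_u>2$.

The \emph{weak topology} on smooth pairs $(\alpha_-,\alpha_+)$ is that of uniform convergence of $\alpha_\pm$ and $d\alpha_\pm$. By Gray's theorem, tight positive pairs form an open set. By \eqref{ric}, $X$, $\sigma$, $\eta$, $r_u$ and $r_s$ vary continuously with the pair, in the uniform norm.

A \emph{sink} is a hyperbolic attracting closed orbit. All measures are invariant probability measures.

\begin{lemma}\label{sink}
An ergodic measure with $\int r_u<0$ is carried by a sink.
\end{lemma}

\begin{proof}
The measure does not charge $\Delta$. Its Lyapunov exponents are $0$, along $X$, and the negative numbers $\int r_u$ and $\int r_s$. The local Pesin stable manifold of a typical point is therefore a disk transverse to $X$. A late and close return of the point, followed by a short slide along the flow, maps this disk into itself as a contraction. The fixed point lies on a sink, which attracts the typical point.
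\end{proof}

\subsection{Consequences of tightness}
A \emph{branching foliation} tangent to $\eta$ is a family of complete immersed surfaces tangent to $\eta$ that cover $M$. They may touch, but do not topologically cross themselves or each other. A leaf contains the $X$-orbit of each of its points. The first assertion below is \cite[Theorem B and the remark following it]{Mas}, and the second is \cite[Theorem 7.2]{BI}.

\begin{theorem}[Massoni; Burago--Ivanov]\label{MBI}
For a tight positive pair, $\eta$ is tangent to a branching foliation $\B$. For every $\epsilon>0$ there are a foliation $\F$, with tangent planes $\epsilon$-close to $\eta$, and a continuous map $h\colon M\to M$, $\epsilon$-close to the identity, that sends each leaf of $\F$ into a leaf of $\B$.
\end{theorem}

Let $M$ be a rational homology sphere, $\gamma$ a knot positively transverse to a plane field, and $v$ a nowhere zero section of that field along $\gamma$. The self-linking number of $\gamma$ is
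\[
\self(\gamma)=\lk(\gamma,\gamma^v)-e(\gamma,v)\in\mathbb Q .
\]
Here $\gamma^v$ is the push-off along $v$, and $e(\gamma,v)$ is the Euler number of the plane field, relative to $v$, on a rational $2$-chain bounded by $\gamma$.

\begin{lemma}\label{ben}
Consider a tight positive pair on a rational homology sphere.
\begin{enumerate}
\item No unknot is transverse to $\eta$.
\item No closed orbit of $X$ is an unknot on which $\eta$ induces the zero framing.
\item In each isotopy class, the knots positively transverse to $\eta$ have $\self$ bounded above.
\end{enumerate}
\end{lemma}

\begin{proof}
A knot transverse to $\eta$ is transverse to both $\xi_\pm^t$ for large $t$. For an unknot, the Bennequin inequality \cite{El} gives $\self\le-1$ both in $M$ and in $-M$. These two numbers are opposite, which proves (1). A closed orbit is Legendrian for $\xi_+$, and its contact framing is the one induced by $\eta$, which proves (2). Part (3) follows from the rational Bennequin inequality \cite{BE}: in a tight structure, $\self(\gamma)\le-\chi(S)/r$ for a rational Seifert surface $S$ with $\partial S=r\gamma$.
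\end{proof}

\section{Dehn filling of taut foliations}\label{filling}

A foliation is \emph{taut} if every leaf meets a closed transversal. The next proposition is a variation on Gabai's operations on suspensions \cite{Ga2}. It allows arbitrary holonomy on the boundary.

\begin{proposition}\label{fill}
Let $Y$ be a compact connected oriented $3$-manifold with a taut foliation transverse to its boundary. Let $\Sigma_1,\dots,\Sigma_k$ be boundary tori such that the foliation of $\Sigma_i$ contains a Reeb annulus, of slope $c_i$. Then every Dehn filling of these tori along slopes $\mu_i\ne c_i$ has a taut foliation transverse to the remaining boundary.
\end{proposition}

\begin{proof}
Call an increasing homeomorphism $\tau$ of a closed interval \emph{universal} if its fixed set is a Cantor set and, between any two gaps, there are gaps on which $\tau>\mathrm{id}$ and gaps on which $\tau<\mathrm{id}$. By a back-and-forth argument any two universal maps are conjugate, by a homeomorphism of either orientation. Nonzero powers of $\tau$ are universal. In particular $\tau^2$ is conjugate to $\tau$, so $\tau$ is a commutator.

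Each $\Sigma_i$ has a positive even number of Reeb annuli. Between them lie \emph{bands}, which are suspensions of homeomorphisms of possibly degenerate intervals. We first make the holonomy of every band universal.

No leaf is a disk, since otherwise all leaves would be disks by Reeb stability. We claim that every leaf $\Lambda$ has a foliated interval bundle with universal holonomy along each boundary circle. If $\Lambda$ is compact with one boundary circle, write $\tau$ as a commutator. Otherwise some class in $H^1(\Lambda;\mathbb Z)$ is nonzero on every boundary circle, and we use powers of $\tau$.

Choose a countable dense set of closed leaves of the bands, including all that bound a band or a gap. Blow up the leaves of $Y$ containing them, inserting these interval bundles (Denjoy blow-up, see \cite{Ga2,KR2}). The foliation remains taut, and every band now has universal holonomy.

Since $\mu_i\neq c_i$, the filling solid torus is Seifert fibered over a disk with fiber $c_i$. In each band choose one gap, that is, an annulus bounded by closed leaves with spiraling leaves inside. It splits the band into two universal bands. For each Reeb annulus, join the two half bands adjacent to it by a product $(\text{half band})\times[0,1]$ that runs parallel to it in the solid torus. Fill the space between this product and the Reeb annulus with half of a Reeb component.

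What remains is a solid torus whose boundary consists alternately of annuli in leaves and of the chosen gaps. The coorientations of the former point alternately in and out. Fill it with a stack of monkey saddles, that is, with the foliation $\ker(\omega+d\varphi)$. Here $\omega$ is a closed form defining a fibration by meridian disks transverse to the Seifert fibers. The function $\varphi$ is pulled back from the base polygon, tends alternately to $+\infty$ and $-\infty$ at the tangential sides, and is monotone along the other sides. This induces a spiral of definite sign on each gap, and we choose the gaps to have those signs.

The resulting foliation is cooriented. All its leaves meet $Y$, so it is taut.
\end{proof}

\section{Unique integrability of the unstable plane field}

Tightness is not used in this section. For a $C^\infty$-generic pair, $X$ vanishes transversally as a section of $\xi_-$, and the link $\Delta$ has finitely many tangencies with $\eta$ \cite{CF,Mas}.

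\begin{definition}
A pair is \emph{mild} if it has these two properties and, at every zero of $X$, both eigenvalues of $DX|_\eta$ have real part greater than $-1/4$.
\end{definition}

\begin{lemma}\label{mild}
Mild pairs are dense in the weak topology.
\end{lemma}

\begin{proof}
Start with a generic pair. Since the trace is positive, the only zeros to correct are the saddles $p$, where $A_p=DX|_{\eta_p}$ has eigenvalues $-l<0$ and $l'>l$. They form an open subset of $\Delta$, along which $\Delta$ is transverse to $\eta$. Choose a smooth function $b$, compactly supported in this subset, with $0\le b<l$ and $l-b<1/4$. Let $B_p$ have eigenvalues $b,-b$ on the respective eigenlines of $A_p$. It is traceless, so it is the Hamiltonian field of a quadratic form $q_p$ on $\eta_p$, for the area form determined by $\Omega$ and $\alpha_-$.

In tubular coordinates $(p,w)$ with $w\in\eta_p$, put $H=\chi(|w|)q_p(w)$. Here $0\le\chi\le1$ equals $1$ near $0$, vanishes beyond $\epsilon$, and satisfies $|r\chi'(r)|\le\epsilon$. Replace $\alpha_+$ by $\alpha_++dH$. This is weakly small, and on the support of $H$ the new vector field is
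\[
(A_p+\chi B_p)w+O(\epsilon|w|).
\]
The matrices $A_p+\chi B_p$ are uniformly invertible there, so no zero is created. The new linear part is $A_p+B_p$, as required.
\end{proof}

From now on in this section the pair is mild.

\begin{lemma}\label{est}
Let $K$ be a compact, backward invariant set containing no sink. There is a constant $C$ such that on $K$, for all $n\in\mathbb N$ and $t\ge0$,
\begin{gather}
\|D\phi^{-n}\|\le C\sum_{j=0}^n S_j\,e^{(n-j)/4},\label{e1}\\
\frac{U_n}{S_n}\|D\phi^{-n}\|\le C\sum_{j=0}^nU_j\,e^{-(n-j)},\label{e2}\\
|D\sigma_t|\le C\sum_{j\ge0}U_j.\label{e3}
\end{gather}
\end{lemma}

\begin{proof}
Every ergodic measure on $K$ has both exponents along $\eta$ greater than $-1/4$. At a zero this is mildness. Otherwise the exponents are $0$ and $\int r_u$, and Lemma \ref{sink} applies. The semi-uniform subadditive ergodic theorem \cite{SS} gives $\|D\phi^{-n}|_\eta\|\le Ce^{n/4}$ on $K$. Since $D\phi^{-1}$ is block triangular with respect to $\eta$, this gives \eqref{e1}. Then \eqref{e2} follows from \eqref{dom}.

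Now differentiate the equation defining $\sigma_t$ with respect to $x$. At time $-\tau$, the coefficient $\partial_yG$ differs from $-\kappa$ by $O(e^{-2(t-\tau)})$. Therefore
\[
|D\sigma_t|\le C\int_0^t\frac{U_\tau}{S_\tau}\|D\phi^{-\tau}\|\,d\tau ,
\]
and summing \eqref{e2} gives \eqref{e3}.
\end{proof}

We say that $\eta$ is \emph{uniquely integrable} near a point if a neighborhood has a foliation tangent to $\eta$ such that every $C^1$ curve tangent to $\eta$ lies in a leaf. A point is \emph{transient} if it is interior to a disk transverse to $X$ that orbits meet a uniformly bounded number of times. Wandering points are transient, so Lemma \ref{mild} and the next theorem prove Theorem \ref{wand}.

\begin{theorem}\label{unique}
For a mild pair, $\eta$ is uniquely integrable near every transient point.
\end{theorem}

\begin{proof}
Take a small flow box $P=[-1,1]^3$ about the point, with coordinates $(s,y,z)$ in which $X$ is parallel to $\partial_s$ and $\eta=\ker(dz-g(y,z)\,dy)$. Orbits cross $P$ a bounded number of times. So $P$ meets no sink, and neither does the closure $K$ of $\bigcup_{t\ge0}\phi^{-t}(P)$. For the same reason $\Theta=\sum_{n\ge0}U_nS_n$ satisfies
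\[
\int_P\Theta\,\Omega=\sum_{n\geq0}\operatorname{vol}\phi^{-n}(P)<\infty .
\]
Choose $s_0$ so that $m(y)=\int_{-1}^1\Theta(s_0,y,z)\,dz$ is integrable. We claim that
\begin{equation}\label{trace}
\sum_{n\ge0}U_n(x)\le C\,m(y)\qquad\text{for all }x=(s_0,y,z)\text{ with }|z|\le1/2 .
\end{equation}

Call $n$ a \emph{record} for $x$ if $e^kU_k(x)\le e^nU_n(x)$ for all $0\le k\le n$. If $n$ is the last record not exceeding $j$, then $U_j(x)\le e^{-(j-n)}U_n(x)$. So it is enough to bound the sum over records. For a record $n$, \eqref{dom} gives
\begin{equation}\label{pliss}
S_k(x)\le e^{-(n-k)}S_n(x)\qquad(0\le k\le n).
\end{equation}
In particular $S_n(x)\ge1$. Let $I$ be the segment in the $z$-direction centered at $x$ of length $\delta/S_n(x)$, where $\delta<1$ is a small constant. We show by induction on $k\le n$ that $S_k$ and $U_k$ differ on $I$ from their values at $x$ by a factor at most $2$.

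This is clear for $k=0$. Suppose it holds up to $k<n$. By \eqref{e1} and \eqref{pliss}, for $j\le k$ we have $\|D\phi^{-j}\|\le Ce^{-(n-j)}S_n(x)$ on $I$. Thus $\phi^{-j}(I)$ has length at most $C\delta e^{-(n-j)}$. Let $\vartheta$ be a H\"older exponent for $r_u$ and $r_s$. Then $\log S_{k+1}$ and $\log U_{k+1}$ vary on $I$ by at most
\[
C\sum_{j\le k}\big(\delta e^{-(n-j)}\big)^\vartheta\le C'\delta^\vartheta .
\]
This is less than $\log2$ for a choice of $\delta$ independent of $x$, $n$ and $k$, which completes the induction.

It follows that $\int_IU_nS_n\,dz\ge\delta\,U_n(x)/4$. Summing over records proves \eqref{trace}.

Since $g$ is a smooth function of the point and of $\sigma$, \eqref{e3} and \eqref{trace} give
\[
|g(y,z)-g(y,z')|\le C\,m(y)\,|z-z'| .
\]
By Gronwall's inequality, solutions of $dz/dy=g$ are unique and depend on their initial values in a bi-Lipschitz way. So they are locally the level curves of a Lipschitz function of $(y,z)$. Along a $C^1$ curve tangent to $\eta$, this function is locally constant where $\dot y\ne0$. Where $\dot y=0$ we also have $\dot z=0$, so its derivative vanishes there too. Hence it is constant.
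\end{proof}

We also need a simpler estimate along sets where the flow expands area.

\begin{lemma}\label{lip}
Let $K$ be compact and backward invariant, with $\int r_u>0$ for every measure on $K$. Then $|\sigma(x)-\sigma(x')|\le C\,d(x,x')$ for all $x\in K$ and $x'\in M$.
\end{lemma}

\begin{proof}
On $K$ the Jacobians $U_n$ decay exponentially and uniformly. By \eqref{e2} we can fix $n\geq1$ with $(U_n/S_n)\|D\phi^{-n}\|<1/4$ on $K$. Write $x_1=\phi^{-n}x$ and $x_1'=\phi^{-n}x'$. By \eqref{ric}, $\sigma(x)$ is a smooth function of $x$ and $\sigma(x_1)$, whose derivative in the second variable is $U_n(x)/S_n(x)$. Hence there is $\delta>0$ such that, for $x\in K$ and $d(x,x')\le\delta$,
\[
|\sigma(x)-\sigma(x')|\le C\,d(x,x')+b\,|\sigma(x_1)-\sigma(x_1')|,\qquad d(x_1,x_1')\le b'\,d(x,x'),
\]
where $b,b'$ depend on $x$ and satisfy $b\le1/2$ and $bb'\le1/2$. Iterate until the distance exceeds $\delta$, at which point the desired bound is trivial. If this never happens, the remainder tends to zero.
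\end{proof}

\section{Tori tangent to the unstable plane field}\label{tori}

In this section and the next, $M$ is a rational homology sphere. A closed connected embedded $C^1$ surface tangent to $\eta$ is null-homologous, so its Euler characteristic vanishes. We call it a \emph{tangent torus}. It is invariant under $\phi^t$. It separates $M$, so a curve positively transverse to $\eta$ meets it at most once. In particular it is a single graph in each flow box of $Z$. By Ascoli's theorem, tangent tori of a weakly convergent sequence of pairs subconverge, in the $C^1$ sense, to a tangent torus of the limit pair.

\begin{lemma}\label{access}
A point that lies on no tangent torus lies on a closed transversal to $\eta$.
\end{lemma}

\begin{proof}
This is the classical argument of Novikov. Let $O$ be the open set of endpoints of positive transversals starting at $p$. Near each point of $\overline O$, the set $O$ contains the tip of every cone strictly above $\eta$. So $\partial O$ is locally the graph of a Lipschitz function that is everywhere tangent to $\eta$, and it is a union of tangent tori. Since $p\in\overline O$, either $p\in\partial O$ or $p\in O$.
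\end{proof}

An ergodic measure is \emph{neutral} if $\int r_u=0$. A compact invariant set is \emph{tame} if it carries no neutral measure. A tame set contains only finitely many sinks. Indeed, a limit of the measures of distinct sinks has $\int r_u\le0$ and charges no sink, which contradicts Lemma \ref{sink} and the ergodic decomposition.

\begin{proposition}\label{tame}
Every positive pair is a weak limit of mild pairs all of whose tangent tori are tame.
\end{proposition}

\begin{proof}
\emph{Step 1: tameness is open.} Let a sequence of pairs converge weakly, with tangent tori $T_n$ converging to a tame torus $T$. Suppose that $T_n$ carries a neutral measure $\nu_n$. Surround the sinks of $T$ by small tubes into which $X$ points. For large $n$ the new vector fields also point inward, so $\nu_n$ lives either in one tube or outside all of them. A limit $\nu$ of the $\nu_n$ is thus an invariant measure on $T$ that either sits on one sink or charges none. In both cases $\int r_u\,d\nu\ne0$, a contradiction.

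In Steps 2 and 3 all pairs are normalized by $\alpha_\pm(Z)=1$. Put $\lambda=e^\sigma/(1+e^\sigma)$ and $\omega=(1-\lambda)\alpha_++\lambda\alpha_-$. Define $\lambda_t$ and $\omega_t$ in the same way from $\sigma_t$. Let $\psi^z$ be the flow of $Z$.

\emph{Step 2: a tangent torus $T$ can be made tame.} We have
\[
\omega\wedge d\omega_t=\omega\wedge\big((1-\lambda_t)d\alpha_++\lambda_td\alpha_-\big)-(X\lambda_t)\,\Omega .
\]
This tends uniformly to $\lambda(1-\lambda)(G-X\sigma)\Omega=0$. So $\omega_t$ and $d\omega_t$ are small on $T$ for large $t$. Fix such a $t$, and then a smooth torus $T'$ so $C^1$-close to $T$ that $\beta=\omega_t|_{T'}$ and $d\beta$ are small.

The flow of $Z$ embeds $T'\times[-1,1]$ in $M$. Let $\pi$ be the projection to $T'$, and let $\chi(z)$ be a fixed cutoff equal to $1$ near $0$. Subtract $\chi\,\pi^*\beta$ from both $\alpha_\pm$. This is weakly small and keeps the normalization. For the new pair, $(1-\lambda_t)\alpha_++\lambda_t\alpha_-$ vanishes on the tangent planes of $T'$. Hence $T'$ is invariant, and $\sigma_t$ is a bounded solution of the new equation \eqref{ric} along its nonconstant orbits. So $T'$ is a tangent torus.

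On $T'$ the vector field is dual, by a fixed area form, to $\alpha_+-\alpha_-$. Given a small $1$-form $\zeta$ on $T'$, add $\lambda_t\chi\pi^*\zeta$ to $\alpha_+$ and $(\lambda_t-1)\chi\pi^*\zeta$ to $\alpha_-$. This keeps $T'$ tangent and realizes any small perturbation of its flow. By Peixoto's theorem we can make that flow Morse--Smale. Its ergodic measures then sit on zeros and on hyperbolic closed orbits, so $T'$ is tame.

\emph{Step 3: nearby tori share their neutral measures.} We claim that the given pair has a weak neighborhood $\mathcal U$, and that there is $\delta>0$, with the following property. If $T_1$ and $T_2=\{\psi^{u(x)}x:x\in T_1\}$ are tangent tori of a pair in $\mathcal U$ and $|u|\le\delta$, then every neutral measure of $T_1$ is carried by $T_2$.

Fix $x\in T_1$. Let $\omega'$ be the combination of $\alpha_\pm$ with constant coefficients that equals $\omega$ at $\psi^{u(x)}x$. It annihilates the vector $D\psi^{u}(X)+(Xu)Z$, which is tangent to $T_2$. Since $\omega'(X)=0$ and $\omega'(Z)=1$,
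\[
Xu(x)=-\int_0^{u(x)}\big((\psi^z)^*\iota_Zd\omega'\big)(X)\,dz .
\]
Write $L_X\omega=r\omega$, so that $r=((1-\lambda)d\alpha_++\lambda d\alpha_-)(X,Z)$. For $\mathcal U$ and $\delta$ small, uniform continuity gives $|Xu-ru|\le|u|$. Now $r$ is cohomologous to $r_s$, so a neutral measure has $\int r\le-2$. Therefore $u$ tends to zero along almost every forward orbit, and vanishes almost everywhere by recurrence. This proves the claim.

\emph{Step 4.} Cover the space of nonempty compact subsets of $M$ by finitely many closed sets $\mathcal C_i$, of Hausdorff diameter much smaller than $\delta$. Let $\mathcal U_i\subset\mathcal U$ consist of the pairs whose tangent tori in $\mathcal C_i$ are all tame. It is open by Step 1. It is also dense: if a pair has a tangent torus in $\mathcal C_i$, Step 2 produces a tame one nearby, and then Step 3 shows that all tangent tori in $\mathcal C_i$ are tame. So $\bigcap_i\mathcal U_i$ is dense in $\mathcal U$. Step 1 did not use the normalization, so a final application of Lemma \ref{mild} finishes the proof.
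\end{proof}

\subsection{The decomposition}\label{decomp}
Fix a tight mild pair whose tangent tori are tame. Their union is compact and tame, so the sinks it contains form a link $L$. Every tangent torus contains a sink, since otherwise $\phi^{-t}$ would shrink its area to zero. These sinks are essential on the torus by Lemma \ref{ben}(2).

Remove small open attracting tubes about $L$ to get a backward invariant manifold $N$, with $X$ transverse to $\partial N$. A tangent torus meets the tubes in annuli about its sinks. So it meets $N$ in annuli, which we call \emph{sectors}. Their boundary curves are longitudes of the tubes, with the framing induced by $\eta$.

Points of the basin of $L$ that are not on $L$ are wandering. So $\eta$ is uniquely integrable near them, and it induces a foliation $\ell$ on $\partial N$.

Choose a smooth \emph{vertical} vector field on $N$, positively transverse to $\eta$ and tangent to $\partial N$. Its flow gives each sector $A$ a collar with height coordinate $z$. Lemma \ref{lip} applies to $A$, so in this collar
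\begin{equation}\label{height}
|dz(v)|\le C\,|z|\,|v|\qquad(v\in\eta).
\end{equation}
Thus a path tangent to $\eta$ of bounded length changes a small height by a bounded factor. It follows that distinct sectors are disjoint, and that a sector passing close to $A$ is a graph over $A$.

The family of sectors is compact. So it is contained in finitely many disjoint \emph{blocks}, each of which is a single sector or a vertical product region between two sectors. To obtain these, cover the family by finitely many thin blocks and merge those that meet. They cannot close up into a cycle, because a vertical line crosses a sector at most once.

The closures of the components of $N$ minus the blocks are the \emph{foliated pieces}. If there is no tangent torus, the only piece is $M$. A boundary component of a foliated piece is a torus made alternately of sectors and of annuli in $\partial N$, which we call \emph{vertical annuli}. Shrink the foliated pieces slightly. The rest of $M$ is a union of tubes and thickened blocks, and its components are the \emph{fibered pieces}. They are circle bundles whose fibers are isotopic, with their framings, to components of $L$. By Lemma \ref{ben}(2),
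\begin{equation}\label{slope}
\text{the fiber of a decomposing torus is never a meridian of a solid torus bounded by it.}
\end{equation}

Every interior point $p$ of a foliated piece $Y$ lies on a closed transversal in $\Int Y$. Indeed, Lemma \ref{access} gives a closed transversal in $M$. It misses all tangent tori, and hence $L$. The flow of $-\chi X$, for a cutoff $\chi$ supported near the tubes, moves it into $\Int N$ while fixing $p$. It then meets no sector, so it stays in $Y$.

\section{The boundary of a foliated piece}\label{pieces}

Let $Y$ be a foliated piece and $A\subset\partial Y$ a sector. Write $A=[0,1]\times\mathbb R/\mathbb Z$, with coordinates $(y,\theta)$, and let $A\times[0,\delta]$ be a thin vertical collar in $Y$.

\begin{lemma}\label{spiral}
After reversing $\theta$ if necessary, some leaf of $\B$ contains the graph of a function $w\colon[0,1]\times[0,\infty)\to(0,\delta)$ that tends uniformly to $0$ as $\theta\to\infty$.
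\end{lemma}

\begin{proof}
No graph over $A$ of positive height is tangent to $\eta$. Such a graph would separate $Y$, whereas closed transversals in $Y$ pass through all interior points.

By \eqref{height}, a leaf through a point of very small positive height contains the graph of a positive function $w$ over $[0,1]\times[-2,2]$. The leaf does not cross itself, and $w$ is not periodic. So, after reversing $\theta$ if necessary, $w(y,\theta+1)\le w(y,\theta)$, with strict inequality somewhere. The absence of crossings preserves this inequality as we extend the graph toward $\theta=+\infty$, so the extension stays in the collar. It stays positive by \eqref{height}. The translates $w(y,\theta+k)$ decrease to a periodic graph tangent to $\eta$, which must be $A$.
\end{proof}

The collar need not lie in the basin of $L$. We can still cross it through transient points.

\begin{lemma}\label{wall}
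There are a piecewise $C^1$ arc $a$ joining the two boundary circles of $A$, and $\delta'>0$, such that $\eta$ is uniquely integrable near every point of the wall $a\times(0,\delta')$.
\end{lemma}

\begin{proof}
For $i=0,1$ let $W_i\subset A$ be the open set of points whose forward orbit leaves $A$ through $y=i$. The complement of $W_0\cup W_1$ is invariant. It has zero area, because $U_t$ decays on $A$. The set $\Delta\cap A$ is finite, since $\Delta$ is a finite union of points and of curves transverse to $\eta$. So $A\setminus\Delta$ is connected, and it contains a point of $\overline{W_0}\cap\overline{W_1}$.

A short arc in $A$ through this point, transverse to $X$, meets both $W_i$. On this arc choose $x_i\in W_i$ whose forward orbit does not meet the arc again. Let $a_0$ be the subarc from $x_0$ to $x_1$. Let $a$ be the union of $a_0$ and two \emph{legs}, the forward orbits of $x_0$ and $x_1$ up to $\partial A$. Reparametrize $A$ so that $a=\{\theta=0\}$.

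Choose a compact arc $a_1\subset\Int a_0$ whose interior contains $a\setminus(W_0\cup W_1)$. Shrink $\delta$ so that the following hold.
\begin{itemize}
\item $X$ is transverse to $a_0\times[0,\delta]$.
\item The points of $(a\setminus\Int a_1)\times[0,\delta]$ lie in the basin of $L$, and so are transient.
\item Orbits starting over the legs, at height at most $\delta$, leave $N$ without meeting $a_1\times[0,\delta]$.
\end{itemize}
Take $w$ from Lemma \ref{spiral}, and $\delta'<\min_yw(y,1)$. Fix $z_0>0$ and consider an orbit segment with both ends in $E=a_1\times[z_0,\delta']$. It stays in $\Int N$ and avoids the wall over the legs. So it crosses $a\times[0,\delta]$ always in the same direction. Traverse the segment so that this is the direction of increasing $\theta$.

Lift the initial point to $\theta=1$, where it lies strictly below the graph of $w$. A leaf of $\B$ through this point contains the segment. It also contains the graph of a function $w'$ on the half strip with $0<w'\le w$. The segment cannot leave this graph, since it neither reaches $y\in\{0,1\}$ nor crosses $\theta=1$ backward. It crosses each line $\theta=k$ at most once, and does so at height at most $\max_yw(y,k)$. This height is less than $z_0$ for large $k$.

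Hence orbits meet $E$ a uniformly bounded number of times. All points of the wall are therefore transient, and Theorem \ref{unique} applies.
\end{proof}

\subsection{Staircases}
Fix a large integer $k$. The graph of $w$ over $[0,1]\times[k,k+1]$ is a disk, which we call the \emph{tread}. By uniqueness in $\partial N$ and in the wall, its edge at $\theta=k+1$ lies strictly below its edge at $\theta=k$. The rectangle of the wall between these edges is the \emph{riser}. Tread and riser form an embedded annulus parallel to $A$, which we call a \emph{staircase}.

Let $\Sigma$ be a component of $\partial Y$. Replace each of its sectors by a staircase and trim the vertical annuli accordingly. This gives a torus $\Sigma'$ isotopic to $\Sigma$. Away from the treads, and after rounding the vertical corners, $\Sigma'$ is transverse to $\eta$ and lies where $\eta$ is uniquely integrable.

The leaves of $\ell$ near a sector spiral down to the riser, cross it, and spiral up on the other side. Collapsing each tread to an arc therefore turns $\Sigma'$ into a torus $\widehat\Sigma$ with a nonsingular cooriented foliation. Each staircase becomes an annulus foliated by arcs that cross it. In particular it contains a closed transversal, which has the slope of the fiber.

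The next proposition is the main use of tightness. The idea of contradicting the Bennequin inequality along the core of a solid torus is due to Colin and Firmo \cite{CF}.

\begin{proposition}\label{reeb}
Suppose that $\Sigma$ bounds a solid torus on the side opposite to $Y$. Then the interiors of its vertical annuli contain two closed leaves of $\ell$ with opposite coorientations in $\Sigma$.
\end{proposition}

\begin{proof}
It suffices to find a Reeb annulus in $\widehat\Sigma$. Its boundary leaves meet no closed transversal, so they avoid the staircases.

Suppose there is none. By Kneser's classification \cite{HH} the foliation of $\widehat\Sigma$ is a suspension. Let $V$ be the solid torus bounded by $\Sigma'$. Either some meridian of $V$ is a closed transversal, or all leaves are meridians. Closed transversals can be pushed off the collapsed treads, since these are compact arcs in leaves. By unique integrability they can then be made smooth and transverse to $\eta$. So the first alternative contradicts Lemma \ref{ben}(1).

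Thus all leaves are meridians. Choose a leaf $\mu$ that misses the treads, and a positively transverse longitude $\gamma_0$ that misses the treads and crosses $\mu$ once. Orient the core of $V$ like $\gamma_0$, and orient $\mu$ to link the core positively. Inserting $q$ turns along the closed leaves near $\mu$ changes $\gamma_0$ into a positively transverse longitude $\gamma_q$. All the $\gamma_q$ are isotopic in $M$ to the core.

Off the treads, let $v$ be a section of $\eta$ along $\Sigma'$ that points into $V$. On the vertical annuli, away from the corners, we take $v=X$. Each added turn increases $\lk(\gamma_q,\gamma_q^v)$ by $1$ and $e(\gamma_q,v)$ by $e(\mu,v)$. So
\begin{equation}\label{growth}
\self(\gamma_q)=\self(\gamma_0)+q\,\big(1-e(\mu,v)\big).
\end{equation}
We will show that $e(\mu,v)\le-1$. Then \eqref{growth} contradicts Lemma \ref{ben}(3).

On a vertical annulus, let $n$ be tangent to $\Sigma'$ and positively transverse to $\eta$. As $X$ points into $V$, we have $\Omega(X,\dot\mu,n)<0$. Since $\alpha(\dot\mu)=0$,
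\[
\Omega(X,\dot\mu,n)=(\alpha_+\wedge\alpha_-)(\dot\mu,n)=e^{-\sigma/2}\,\alpha_+(\dot\mu)\,\alpha(n).
\]
Hence $-\mu$ is positively transverse to $\xi_+$ on the vertical annuli.

Choose small disks $D\subset\Int D'$ in a vertical annulus, centered on $\mu$. There is a smooth curve $\mu'$, $C^1$-close to $-\mu$, that is positively transverse to $\eta$ outside $D$ and to $\xi_+$ in $D'$. To construct it, start in $D$ and follow a slightly tilted line field once around. By uniqueness this path stays close to $\mu$, so it can be closed up inside $D$ by a $C^1$-small correction.

The forward orbits of $D'$ run into a tube and never return to $N$. So for any $t>0$, the time-$t$ map of a suitable multiple of $X$ is a diffeomorphism $\Psi(x)=\phi^{\tau(x)}(x)$, with $0\le\tau\le t$, such that $\tau=t$ on $D$ and $\tau=0$ on $\mu'\setminus D'$. The contact structure $\xi'=\Psi^*\xi_+^t$ is tight. All the planes involved contain $X$, so
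\[
\xi'(x)=\xi_+^{\,t-\tau(x)}(x).
\]
For large $t$ the curve $\mu'$ is positively transverse to $\xi'$. Indeed, along $\mu'$ this plane field equals $\xi_+$ in $D$, lies between $\xi_+$ and $\eta$ in $D'\setminus D$, and is close to $\eta$ elsewhere.

The linear homotopy from $\xi'$ to $\eta$ stays transverse to $\Sigma'$ along $\mu'$, so it preserves the relative Euler number. The curve $\mu'$ is an unknot, and $v$ gives it the zero framing. The Bennequin inequality for $\xi'$ now reads
\[
-1\ge\self(\mu')=-e(-\mu,v)=e(\mu,v).\qedhere
\]
\end{proof}

\begin{proposition}\label{taut}
Each foliated piece $Y$ carries a taut foliation transverse to its boundary. It can be chosen to have a Reeb annulus, of the fiber slope, on every boundary torus that bounds a solid torus on the side opposite to $Y$.
\end{proposition}

\begin{proof}
Fix a height $\delta''$ much smaller than $\delta'$. There is a compact set $Y_0\subset\Int Y$ such that, for every foliation close to $\eta$, each leaf in $Y$ meets either $Y_0$ or one of the collars $A\times[0,\delta'']$. Choose finitely many closed transversals to $\eta$ in $\Int Y$ that meet every plaque through $Y_0$ of every such foliation. Take $k$ so large that the staircases are much lower than these curves and than $Y_0$. Finally take $\F$ from Theorem \ref{MBI}, with $\epsilon$ very small.

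By \eqref{height}, the leaf of $\F$ through a corner of a tread contains a low graph over $[0,1]\times[k,k+1]$. By uniqueness in $\partial N$ and in the wall, its boundary is close to that of the tread. So $\F$ has staircases too. Tilting their treads gives annuli transverse to $\F$ and foliated by crossing arcs. Cut off the collars below these annuli. The result is a copy $Y'$ of $Y$ whose boundary is transverse to $\F$.

Consider a leaf of $\F|_{Y'}$. If it meets $Y_0$, it meets one of the chosen transversals. Otherwise it has a point of height at most $\delta''$. From there follow it in the $y$-direction, and then along $\partial N$, where $\F$ is close to $\ell$. It spirals down to a staircase and meets the closed transversal there. So $\F|_{Y'}$ is taut.

Let $c$ be one of the closed leaves given by Proposition \ref{reeb}. Compose $h|_{\partial N}$ with the projection to $\partial N$ along $X$. This map is close to the identity, hence onto. By unique integrability it sends leaves of $\F|_{\partial N}$ into leaves of $\ell$. So some leaf of $\F|_{\partial N}$ stays in a thin annulus about $c$. It accumulates on a closed leaf parallel to $c$, with the same coorientation. Thus the boundary torus of $Y'$ has two closed leaves of the fiber slope with opposite coorientations. Between them lies a Reeb annulus.
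\end{proof}

\section{Reebless foliations from tight pairs}

We use three classical facts. A compact oriented manifold other than $S^1\times S^2$ with a taut foliation transverse to its boundary is irreducible; this is the theorem of Novikov and Rosenberg, applied to the double when there is boundary \cite{Ca2}. An irreducible manifold bounded by tori is a solid torus or has incompressible boundary. Finally, by Gabai \cite{Ga1}, a closed oriented irreducible manifold has a taut foliation if $b_1>0$, and a Reebless foliation if it contains an incompressible torus.

Seifert manifolds are handled by known classification results.

\begin{lemma}\label{seifert}
Theorem \ref{main} holds for Seifert fibered rational homology spheres.
\end{lemma}

\begin{proof}
If $M$ contains an incompressible torus, it is irreducible and Gabai's theorem applies. Otherwise $M$ is $\mathbb{RP}^3\#\mathbb{RP}^3$, or it fibers over $S^2$ with at most three singular fibers. If it is not an L-space, it has a taut foliation \cite{LS}.

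In the remaining cases $M$ is an L-space, and every tight contact structure on $\pm M$ has nonzero Ozsv\'ath--Szab\'o invariant. For three singular fibers this is the theorem of Matkovi\v c \cite{Mat}. For $S^3$, lens spaces and $\mathbb{RP}^3\#\mathbb{RP}^3$ it holds because all tight structures are Stein fillable \cite{El,Ho,Co1}. The degree formula for the invariant \cite{OS2} then gives
\[
4\,d(M,\mathfrak s)=\theta_M(\xi_+)+2,\qquad 4\,d(-M,\mathfrak s)=\theta_{-M}(\xi_-)+2 .
\]
Here $d$ is the correction term, $\theta$ is Gompf's invariant \cite{Go}, and $\mathfrak s$ is the spin$^c$ structure of the homotopic plane fields $\xi_\pm$, up to conjugation. Both $d$ and $\theta$ change sign with the orientation of $M$. Adding the two equations gives $0=4$, so these cases do not occur.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Gabai's theorem we may assume that $M$ is a rational homology sphere. Perturb the pair by Proposition \ref{tame}, keeping it tight, and decompose $M$ as in Section \ref{decomp}. Each decomposing torus separates $M$ into two \emph{sides}, so the pieces are the vertices of a finite tree.

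Let $P$ be a piece, and let $P^+$ be its union with some of the complementary sides that are solid tori. If $P$ is foliated, then $P^+$ has a taut foliation transverse to its boundary, by Propositions \ref{taut} and \ref{fill} and by \eqref{slope}. If $P$ is fibered, then $P^+$ is Seifert fibered by \eqref{slope}. In both cases $P^+$ is irreducible if its boundary is nonempty.

We claim that every side is irreducible, and argue by induction on the number of its pieces. A side consists of the piece $P$ adjacent to its boundary, together with smaller sides. Each smaller side is irreducible, so it is a solid torus or has incompressible boundary. Add the solid tori to $P$ to get $P^+$, which is irreducible. If other sides remain, then $P^+$ has at least two boundary components, so its boundary is incompressible. Gluing irreducible manifolds along incompressible tori preserves irreducibility, which proves the claim.

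If some decomposing torus has no solid torus side, then it is incompressible and $M$ is irreducible. Gabai's theorem gives a Reebless foliation.

Otherwise choose a solid torus side for every decomposing torus, and orient the corresponding edge of the tree away from that side. Some vertex $P$ has no outgoing edge, and then $M=P^+$. If $P$ is foliated, then $M$ has a taut foliation and is irreducible. If $P$ is fibered, Lemma \ref{seifert} applies.
\end{proof}

\begin{proof}[Proof of Corollaries \ref{iff} and \ref{pA}]
A Reebless foliation of an irreducible manifold is approximated by universally tight contact structures of both signs \cite{Co2,Bo}, and these form a positive pair. Together with Theorem \ref{main}, this proves Corollary \ref{iff}. A bi-contact structure is a positive pair, and L-spaces carry no taut foliation \cite{OS1,Bo,KR1}. This proves Corollary \ref{pA}.
\end{proof}

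\end{document}
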